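\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{\bf Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vw}{\operatorname{vw}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\orb}{\chi_{\mathrm{orb}}}

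\begin{document}
\title[Langlands duality and ramified instantons]
{Langlands duality and ramified instantons on $\C\mathrm{P}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vafa and Witten predicted that the Euler characteristics of moduli spaces of $G$-instantons are the coefficients of a modular or mock modular form, and that $\tau\mapsto-1/\tau$ replaces $G$ by its Langlands dual. For instantons which are singular along surfaces, Gukov and Witten predicted that this map also exchanges the holonomy of the singularity with the parameter that counts monopoles. We prove both predictions on $\C\mathrm{P}^2$ and on every smooth projective toric surface, with parabolic structures of any type along the invariant curves. The proof is uniform in the semisimple group $G$, and so it includes $G_2$, $F_4$ and $E_8$. We also determine the holomorphic anomaly in the fully ramified and unramified cases.
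\end{abstract}
\maketitle

\section{Introduction and statement of results}

Malmendier and Ono \cite{MO} showed that the Donaldson invariants of $\C\mathrm{P}^2$ can be computed from the mock modular form of Mathieu moonshine. Their proof shows that other forms with the same shadow do equally well. What the four-manifold detects is the modular anomaly, which physics traces to electric-magnetic duality. In $\mathcal N=4$ gauge theory this duality makes a sharper prediction: instanton counts should themselves be the coefficients of a mock modular form. We prove this for every gauge group, and for instantons which may be singular along curves.

Throughout, $\tau\in\mathbb H$, $y=\operatorname{Im}\tau$, $e(z):=e^{2\pi iz}$ and $q:=e(\tau)$. Let $S$ be a smooth projective toric surface with invariant curves $D_1,\dots,D_k$ in cyclic order. Thus $k=\chi(S)$, and the canonical class is $K=-\sum D_i$. Let $H$ be a positive multiple of an ample class with $H^2=1$, and put $h_i:=H\cdot D_i$. For $\C\mathrm{P}^2$, the $D_i$ are the three coordinate lines.

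Let $G$ be a connected complex semisimple group of rank $\ell$, with maximal torus $T$, Weyl group $W$ and cocharacter lattice $\Lambda$. We fix a $W$-invariant inner product on $V:=\Lambda\otimes\R$, rational on $\Lambda$, and identify $V$ with its dual. The roots form a subset $\Phi$ of $\Lambda^*$, and $\beta^\vee=2\beta/|\beta|^2$. The Langlands dual $G^\vee$ has cocharacter lattice $\Lambda^*$ and roots $\Phi^\vee$, and we give it the same inner product. We write $|\Lambda|$ for the covolume of a lattice.

A {\it surface operator} on $D_i$ is a pair $(\alpha_i,\eta_i)\in V^2$ such that, for all $\beta\in\Phi$,
\begin{equation}\label{adm}
|(\beta,\alpha_i)|<1,\qquad |(\beta^\vee,\eta_i)|<1,\qquad
(\beta,\alpha_i)=0\iff(\beta,\eta_i)=0 .
\end{equation}
The pair $(0,0)$ means that there is no operator. Let $P(\omega)$ be the parabolic subgroup whose roots satisfy $(\beta,\omega)\ge0$. A {\it parabolic bundle} is a $G$-bundle $\cF$ on $S$ with a reduction of each $\cF|_{D_i}$ to $P(\alpha_i)$. It is the algebraic counterpart of a connection with holonomy $\exp(2\pi i\alpha_i)$ around $D_i$. Its {\it topological type} $\ft$ consists of the flux $\mu\in H^2(S,\pi_1G)$, the instanton number $n$, the degrees $m_i\in V$ of the reductions, and the relative positions of the reductions at the points $D_i\cap D_{i+1}$. We normalize $n$ so that a $T$-bundle with Chern class $c\in H^2(S,\Lambda)$ has $n=-c\cdot c/2$.

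Let $\vw(\ft)$ be the orbifold Euler characteristic of the moduli stack of $H$-semistable parabolic bundles of type $\ft$. For generic $\alpha$ all of them are stable, and this is the Euler integral of $1/|\mathrm{Aut}\,\cF|$. Strictly semistable bundles are weighted in the manner of Joyce, as we explain in Section~\ref{inv}. With $\su_i:=\alpha_i\tau+\eta_i$, put $m\cdot\su:=\sum(m_i,\su_i)$ and
$$
\alpha\cdot\su:=\sum_i\Big(D_i^2\,(\alpha_i,\su_i)+(\alpha_i,\su_{i+1})+(\su_i,\alpha_{i+1})\Big).
$$
The last two products are computed at $D_i\cap D_{i+1}$, in a maximal torus contained in both parabolic subgroups. The {\it Vafa-Witten series} is
\begin{equation}\label{Z}
Z_G(\tau;\alpha,\eta):=\sum_{\ft}\vw(\ft)\,q^n\,e\big(-m\cdot\su-\tfrac12\alpha\cdot\su\big).
\end{equation}
The predictions of Vafa and Witten \cite{VW} (see also \cite{Wu}) and of Gukov and Witten \cite{GW} take the following form.

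\begin{conjecture}[$S$-duality]
Up to a factor of automorphy and a non-holomorphic correction, $Z_G(-1/\tau;\alpha,\eta)$ equals $Z_{G^\vee}(\tau;\eta,-\alpha)$.
\end{conjecture}

We show that $Z_G$ is a finite sum of indefinite theta series. Its completion $\widehat Z_G$, defined in (\ref{Zhat}), is obtained in two steps. We first replace the step functions in these series by their Gaussian means. We then add a correction like the one which turns $E_2$ into $E_2-3/\pi y$.

\begin{theorem}\label{main}
For all $G$, $S$, $H$ and all surface operators $(\alpha,\eta)$, the series $Z_G$ converges absolutely. We have $\widehat Z_G=\sum_Nc_N(y)q^N$, where $c_N(y)$ tends to the coefficient of $q^N$ in $Z_G$ as $y\to\infty$, and
$$
\widehat Z_G(-1/\tau;\alpha,\eta)=(-1)^\ell\,|\Lambda|^{-k}\,(\tau/i)^{k\ell/2}\,\widehat Z_{G^\vee}(\tau;\eta,-\alpha).
$$
\end{theorem}

Our second theorem describes the failure of holomorphy. Write $\widehat Z_G(\tau;0,0)=|\Lambda|^{-1}\sum_\mu\widehat\cZ_{\Phi,\mu}$ as a sum over fluxes. The summands depend on $G$ only through $\Phi$, and we put $\widehat\cZ=1$ in rank $0$. For a hyperplane $V_L\subset V$ spanned by roots, let $\nu$ be a unit normal, $\Phi_L:=\Phi\cap V_L$ and $n_L:=\frac12\#(\Phi\setminus\Phi_L)$. Let $W_L$ be the Weyl group of $\Phi_L$. Below, $c$ runs over the lifts of $\mu$ to $H^2(S,\Lambda/\Z\Phi_L^\vee)$. Its projection to $V_L$ is a flux for $\Phi_L$. Its normal component is $(\nu,c)=c_+H+c_-$, where $c_-\cdot H=0$. We put $\Omega_c:=\bar q^{\,c_+^2/2}q^{-c_-\cdot c_-/2}$.

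\begin{theorem}\label{anomaly}
{\rm (1)} If every $\alpha_i$ is regular, then the second step of the completion is void. The derivative $y^{1/2}\partial_{\bar\tau}\widehat Z_G$ is a finite sum of products of a Kronecker function, a Siegel theta function, and a completed theta series of the same kind for a root system of rank $\ell-1$.

{\rm (2)} Each $\widehat\cZ_{\Phi,\mu}$ has weight $k\ell/2$ on a congruence subgroup, and
$$
\frac{\partial\widehat\cZ_{\Phi,\mu}}{\partial\bar\tau}=\frac{1}{4\pi i(2y)^{3/2}}\sum_{V_L}\frac{n_L\,\#W_L}{\#W}\sum_c\Big(-K\cdot H+4\pi y\,(K\cdot c_-)\,c_+\Big)\,\Omega_c\,\widehat\cZ_{\Phi_L,c}.
$$
In both cases $Z_G$ is therefore (mixed) mock modular of depth at most $\ell$.
\end{theorem}

\begin{remark}
If $G$ is simple and not simply laced, then the customary normalizations of the inner product for $G$ and $G^\vee$ differ by a factor $n_G\in\{2,3\}$. In those normalizations the map in Theorem~\ref{main} is $\tau\mapsto-1/n_G\tau$. Our series count bundles, without point-like instantons. We do not treat non-toric surfaces or Betti numbers.
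\end{remark}

For $\mathrm{SU}(2)$ on $\C\mathrm{P}^2$ without surface operators, these results are due to Klyachko \cite{Kl}, Zagier \cite{Za} and Vafa and Witten \cite{VW}. Manschot \cite{Ma} treated $\mathrm{SU}(3)$. Formulas for $\mathrm{SU}(N)$ on rational surfaces, with their completions, are developed in \cite{AMP,Al,AC,CM}, and toric methods are used in \cite{To,GJK,KPT}. These works concern groups of type $A$. Kapranov \cite{Kap} related the variation of parabolic $G$-bundles along a curve to Eisenstein series for loop groups.

Our proof builds on several known ideas. These are the description of toric bundles by buildings \cite{Kl,KM}, the folded galleries of \cite{De,GL}, Arthur's truncation \cite{Ar}, and the smoothing of indefinite theta series \cite{Vi,Zw,ABMP}. The new point is that {\it orbifold} Euler characteristics are counted by galleries with exactly $\ell$ folds. This count depends only on the reflection arrangement, which $G$ and $G^\vee$ share, and the folds produce a pair of dual lattices.

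In Section~\ref{theta} we prove a transformation law for theta series whose support touches the null cone. In Section~\ref{toric} we compute $\vw(\ft)$. We prove Theorem~\ref{main} in Section~\ref{proof1} and Theorem~\ref{anomaly} in Section~\ref{proof2}, and we end with examples.

\section{Certain indefinite theta series}\label{theta}

Let $E$ be a real vector space of dimension $d$, with a nondegenerate quadratic form $Q(\lambda)=\frac12B(\lambda,\lambda)$ having $2\ell$ negative squares. We fix rational structures on $E$ and $V$ for which $Q(\lambda)$ and $|\zeta|^2$ are rational. A {\it kernel} is an even function $\kappa(\lambda,\zeta)$ on $E\times V$ which is constant on the chambers of a finite arrangement of rational linear hyperplanes, and which has the following properties.

\begin{itemize}
\item[(K1)] For every $\lambda$, the limit of $\kappa(\lambda',\zeta)$ as $\lambda'\to\lambda$ through generic points exists for almost all $\zeta$. We denote it by $\kappa(\lambda,\zeta)$.
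\item[(K2)] We have $\kappa(\lambda,\zeta)=0$ if $Q(\lambda)+\frac12|\zeta|^2<0$.
\item[(K3)] The Gaussian mean
$\widehat\kappa(\lambda;y):=(2y)^{\ell/2}\int_V\kappa(\lambda,\zeta)e^{-2\pi y|\zeta|^2}d\zeta$
satisfies Vign\'eras's equation $(\lambda\cdot\partial_\lambda-\Delta_B/4\pi)\,\widehat\kappa(\lambda;1)=0$ in the sense of distributions.
\end{itemize}

Put $\kappa^+(\lambda):=\lim_{y\to\infty}\widehat\kappa(\lambda;y)$. For a coset $\cL$ of a rational lattice in $E$, and $a,b\in E$, we define
$$
\theta_\cL(\tau;a,b):=\sum_{\lambda\in\cL+a}\widehat\kappa(\lambda;y)\,q^{Q(\lambda)}\,e\big(B(\lambda-a/2,b)\big).
$$
We define $\theta^+_\cL$ in the same way, using $\kappa^+$.

\begin{proposition}\label{thetaprop}
Both series converge absolutely. There is a polynomial $\cP_\cL(\tau;a,b;X)$ in $X$, with constant term $\theta_\cL$, such that the following hold.

{\rm (1)} If $\cL$ is a lattice, with dual $\cL^*$ and covolume $|\cL|$ for $B$, then
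$$
\cP_\cL(-1/\tau;a,b;\tau^2X-\tau)=(-1)^\ell|\cL|^{-1}(\tau/i)^{d/2}\,\cP_{\cL^*}(\tau;b,-a;X).
$$

{\rm (2)} Let $g$ lie in a sufficiently small congruence subgroup. If $g$ has bottom row $(\mathsf c,\mathsf d)$ and $j=\mathsf c\tau+\mathsf d$, then, with the usual theta multiplier,
$$
\cP_\cL(g\tau;a,b;j^2X-\mathsf cj)=j^{d/2}\,\cP_\cL(\tau;(a,b)g;X).
$$

{\rm (3)} The function $\widehat\theta_\cL:=\cP_\cL(\tau;a,b;1/2iy)$ has an expansion $\sum c_N(y)q^N$, and $c_N(y)$ tends to the coefficient of $q^N$ in $\theta^+_\cL$.
\end{proposition}

The substitutions in (1) and (2) preserve $X=1/2iy$, so $\widehat\theta_\cL$ is modular. By (2), the polynomial $\cP_\cL$ is determined by the functions $\theta_\cL$.

\begin{proof}
On the support of $\kappa$, the form $Q^\sharp:=Q(\lambda)+\frac34|\zeta|^2$ is at least $\frac14|\zeta|^2$. A zero of $Q^\sharp$ in the relative interior of a face is a minimum, so it lies in the radical of $Q^\sharp$ on the span of that face. Hence the zeros form a finite union of rational cones. After triangulating and subdividing barycentrically, we may cut the support into simplicial cones on each of which $\kappa$ is constant and the zeros form a face. In one such cone, let this face be generated by vectors $(z_j,0)$, with $z_j$ in the lattice underlying $\cL$. Then $B(z_i,z_j)=0$, we have $B(z_j,\lambda)\ge0$ on the cone, and $Q^\sharp$ is bounded below by a positive definite form on the opposite face.

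Choose a generic rational $v\in E$. For small $s>0$ consider
\begin{equation}\label{G}
\cG(s,u):=\sum_{\lambda\in\cL+a}\widehat\kappa(\lambda+sv;y)\,q^{Q(\lambda)}\,e\big(B(\lambda-a/2,b)+uB(\lambda,v)\big).
\end{equation}
We write $\widehat\kappa$ as an integral and treat each cone separately. Summing over translations by the $z_j$ gives the factor
$$
\prod_j\Big(1-q^{B(z_j,\lambda)}\,e\big(B(z_j,b)+uB(z_j,v)\big)\Big)^{-1}.
$$
We have $B(z_j,\lambda+sv)\ge0$, and $B(z_j,\cL+a)$ is discrete. So either $B(z_j,\lambda)$ exceeds a positive constant, or it is zero and $B(z_j,v)>0$. The geometric series therefore converge for small $\operatorname{Im}u>0$. What remains is the part of the cone where the coordinates along the $z_j$ lie in $[0,1)$. There $Q^\sharp$ grows quadratically, so (\ref{G}) converges absolutely.

Let $\delta(\lambda)$ be the essential infimum of $|\zeta|$ subject to $\kappa(\lambda,\zeta)\ne0$. By (K1), we may apply the same estimate with $v$ running through a generic basis of $E$ and its negatives. This shows that for each $t>0$ there is an $\epsilon>0$ with
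\begin{equation}\label{major}
\sum_{\lambda\in\cL+a}\exp\Big(-t\big(Q(\lambda)+\tfrac34\delta(\lambda)^2\big)+\epsilon|\lambda|\Big)<\infty .
\end{equation}
Moreover $|\widehat\kappa(\lambda;y)|\le Ce^{-3\pi y\delta(\lambda)^2/2}$. Hence $\theta_\cL$ and $\theta_\cL^+$ converge absolutely, the coefficients of $\theta_\cL$ tend to those of $\theta_\cL^+$, and $\cG(0,u)$ is holomorphic at $u=0$ with value $\theta_\cL$.

For fixed $\lambda$, the $\zeta$ in the remaining part of a cone form a polyhedron whose facets move linearly with $s$. Its combinatorial type depends on the signs of finitely many rational linear forms in $\lambda+sv$. It is therefore constant for $0<s\le s_0$, with $s_0$ independent of $\lambda$. Its Gaussian measure is then smooth on $[0,s_0]$. The $r$th derivative is a sum of integrals over faces, and is at most $Cy^{r/2}$ times the supremum of $e^{-3\pi y|\zeta|^2/2}$ on the polyhedron. Thus $u^d\cG(s,u)$ is smooth in $s\in[0,s_0]$ and holomorphic near $u=0$.

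We let $\cP_\cL$ be the homogeneous part of degree $0$ in the expansion of $e(suQ(v))\,\cG(s,u)$ at $(0,0)$. It is a polynomial in $X=s/u$ with constant term $\theta_\cL$, and
\begin{equation}\label{res}
\partial_X\cP_\cL\big|_{X=0}=\operatorname{Res}_{u=0}\,\partial_s\cG(0,u).
\end{equation}
The coefficient of $X^r$ involves at most $r$ derivatives in $s$, so each of its $q$-coefficients is $O(y^{r/2})$. This proves (3).

The function $f_\tau(\lambda):=\widehat\kappa(\lambda;y)q^{Q(\lambda)}$ is bounded, by (K2). By (K3), $f_i$ is an eigenvector of weight $d/2$ for the rotation subgroup in the Weil representation on tempered distributions. As in \cite{Vi}, the Fourier transform of $f_{-1/\tau}$ is then $(-1)^\ell(\tau/i)^{d/2}f_\tau$. So $\theta_\cL$, as a distribution in $(a,b)$, obeys the usual laws under $\tau\mapsto-1/\tau$ and under a congruence subgroup. These laws hold pointwise wherever both sides converge locally uniformly. This is the case at $(a+sv,b+tv)$ for small $s>0$, because no $B(z_j,\lambda+sv)$ vanishes. With $u=s\tau+t$ we have there
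$$
\theta_\cL(\tau;a+sv,b+tv)=e\big(B(v,sb-ta)/2\big)\,e\big(suQ(v)\big)\,\cG(s,u).
$$
The first factor is invariant under the simultaneous action of $\mathrm{SL}_2(\Z)$ on $(a,b)$ and $(s,t)$, and $X=s/u$ transforms as stated. Take $(s,t)$ in the open set where $s$ is positive on both sides, scale it by $\epsilon\to0$, and compare constant terms. This gives (1) and (2).
\end{proof}

\section{Toric bundles and folded galleries}\label{toric}

In this section $M$ denotes the identity component of the centralizer in $G$ of a subgroup of $T$, and $W_M$ is its Weyl group. For a parabolic subgroup $P\supset T$ of $M$, let $\fa_P^+$ be the relatively open cone of those $\omega\in V$ which define $P$, and let $\fa_P$ be its span. For generic $\xi\in V$ we put
$$
\chi_P(\xi):=\chi_c\{\omega\in\fa_P^+:(\xi,\omega)\ge0\}.
$$
If $M$ is semisimple, this is $(-1)^{\dim\fa_P}$ when $\xi$ is positive on all edges of $\fa_P^+$, and $0$ otherwise. If $M$ is not semisimple it vanishes, because a closed half-line has $\chi_c=0$. Let $\varepsilon_P$ be the Gaussian mean of $\chi_P$. For example, in $G$ we have $\varepsilon_G=1$, and $\varepsilon_P=-1/2$ for maximal $P$.

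\subsection{The invariants}\label{inv}
A reduction of a parabolic bundle $\cF$ to $P$, defined away from finitely many points, has a degree $\xi\in\fa_P$. For $\omega\in\fa_P^+$, the number $(\xi,\omega)$ is the ordinary $H$-degree in the direction $\omega$ plus $\sum h_i(\alpha_i,\omega)$. Each product here is computed in a torus common to both reductions at the generic point of $D_i$. The bundle is {\it semistable} if these numbers are never positive. Semistable bundles of a given type form a bounded family, and so does the set $R_P(\cF)$ of reductions with $\xi=0$.

For a stack with diagonalizable stabilizers, let $\orb$ be the Euler integral of $1/|\mathrm{Aut}|$, where $1/\infty=0$. Let $A=\mathrm{Aut}\,\cF$, and let $T_A$ be a maximal torus of $A$. Summing over standard parabolic subgroups, we put
\begin{equation}\label{wt}
\wt(\cF):=\frac{1}{\chi(A/T_A)}\sum_P\varepsilon_P\;\orb\,[R_P(\cF)/T_A].
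\end{equation}
This is a constructible function, and it equals $1/|A|$ for stable $\cF$. We define $\vw(\ft)$ to be its Euler integral over the isomorphism classes of semistable bundles of type $\ft$. This is Joyce's construction \cite{Jo}, in the form given to it for general stacks in \cite{BIK}. We use solid angles as the measure on chambers, and orbifold Euler characteristics in place of ordinary ones.

\subsection{Chains in a building}
Let $\fB(M)$ be the vector building of $M$, whose points are the filtrations defined by real cocharacters. Any two points lie in a copy of $V$, and so have an inner product $\langle x,x'\rangle$. A {\it chain} is a tuple $x=(x_1,\dots,x_k)$ in $\fB(M)$, indexed cyclically. It is {\it semistable} if $\deg_x\omega:=\sum h_i\langle x_i,\omega\rangle\le0$ for all $\omega\in\fB(M)$.

The {\it shape} $\fs$ of $x$ records the conjugacy classes of the pairs $(x_i,x_{i+1})$. For $w\in W_M$ and $\lambda\in V^k$ we always put $\lambda_{k+1}:=w\lambda_1$. We say that $(w,\lambda)$ has shape $\fs$ if the pairs $(\lambda_i,\lambda_{i+1})$ lie in these classes. The number
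\begin{equation}\label{Q}
Q_w(\lambda):=-\frac12\sum_iD_i^2\,|\lambda_i|^2-\sum_i(\lambda_i,\lambda_{i+1})
\end{equation}
depends only on the shape, and we also denote it by $Q(x)$.

For a semistable chain, let $R_M(x)$ be the formal sum, with coefficients $\varepsilon_P$, of the sets of points of degree $0$ in $M/P$. Let $Y_M(\fs)$ be the union of the $R_M(x)$ over all semistable chains of shape $\fs$. It is a real linear combination of $M$-varieties.

\begin{lemma}\label{fixed}
Let $D\subset T$ be a closed subgroup, and let $M'=Z_M(D)^0$. A chain fixed by $D$ is a chain in $\fB(M')$. It is semistable for $M$ if and only if it is so for $M'$, and then $R_M(x)^D=R_{M'}(x)$. In particular $R_M(x)^D=0$ if $D$ is infinite.
\end{lemma}

\begin{proof}
For an unstable chain, $\deg_x$ has a unique maximum on the unit sphere \cite{Ke}. This point is fixed by $D$, which proves the claim about semistability. For semistable $x$, the coefficient in $R_M(x)$ of a point of $M/P$ of degree $\xi$ is the limit, as $\epsilon\to0$, of the Gaussian mean of $\chi_P(\xi+\epsilon\zeta)$. Indeed this limit vanishes unless $\xi\ge0$ on $\fa_P^+$, which forces $\xi=0$. The $D$-fixed points of $M/P$ form orbits $M'/(M'\cap P')$, with $P'\supset T$ conjugate to $P$. As $P'$ runs over all parabolic subgroups containing $T$ with a given $M'\cap P'$, the cones $\fa_{P'}^+$ subdivide $\fa^+_{M'\cap P'}$. The lemma follows from the additivity of $\chi_c$.
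\end{proof}

Let $\T$ be the torus of $S$, let $\mathsf N$ be its cocharacter lattice, and let $\mathsf e_i\in\mathsf N$ be the ray generators.

\begin{lemma}\label{loc}
We have
$$
\vw(\ft)=\frac1{\#W}\sum_\rho\sum_\fs\orb\,[Y_{M_\rho}(\fs)/T].
$$
Here $\rho:\mathsf N\to T$ runs over homomorphisms of finite order, and $M_\rho=Z_G(\rho)^0$. The inner sum is over shapes for $M_\rho$, together with decompositions
$$
\lambda_i=\lambda_i^\circ+a_i,\qquad a_i\in W\alpha_i,\qquad \exp(2\pi i\lambda_i^\circ)=\rho(\mathsf e_i),
$$
which give the type $\ft$. This type has flux $\sum\lambda_i^\circ D_i$ and $n=Q_w(\lambda^\circ)$. The relative positions are those of the pairs $(a_i,a_{i+1})$. The degree $m_i$ is the projection of $\lambda^\circ_{i-1}+D_i^2\lambda^\circ_i+\lambda^\circ_{i+1}$ to $\fa_{P(a_i)}$.
\end{lemma}

\begin{proof}
Only $\T$-fixed isomorphism classes contribute to the Euler integral. For such an $\cF$, let $\tilde A$ be the group of automorphisms covering elements of $\T$, and let $\tilde T\supset T_A$ be a maximal torus of $\tilde A$. An {\it equivariant structure} $\sigma$ is a lift to $\tilde A$ of a finite cover of $\T$, taken up to further covers. A $T_A$-orbit with finite stabilizers is $\tilde T$-invariant exactly when it is fixed pointwise by some $\sigma$ with values in $\tilde T$, and this $\sigma$ is unique. Also, the fixed locus of $\sigma$ on $A/T_A$ consists of one copy of $A^{\sigma'}/T_A$ for each conjugate $\sigma'$ in $\tilde T$. Localizing the numerator and denominator of (\ref{wt}), we obtain $\wt(\cF)=\sum_\sigma\wt(\cF,\sigma)$. The sum is over conjugacy classes, and $\wt(\cF,\sigma)$ is defined by (\ref{wt}) using invariant reductions and automorphisms.

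We describe the pairs $(\cF,\sigma)$ as in \cite{Kl,KM}. The kernel of the cover acts on the fibre over $1\in\T$ through a homomorphism $\rho$. Consider the chart $\C^2$ at $D_i\cap D_{i+1}$. A frame at the origin extends equivariantly to the formal neighbourhood, first along the two reductions and then over the plane. The extension is algebraic because the action is contracting. So on this chart the bundle and the reductions are constant, and the cover acts through a maximal torus common to both parabolic subgroups. The two rays give rational cocharacters $\lambda_i^\circ,\lambda_{i+1}^\circ$ of this torus, and the reductions give $a_i,a_{i+1}$. Put $x_i=\lambda_i^\circ+a_i\in\fB(M_\rho)$.

A root of $M_\rho$ is integral on $\lambda_i^\circ$ and has absolute value less than $1$ on $a_i$. Hence $x_i$ records exactly the filtration $\lambda_i^\circ$ and the invariant reduction along $D_i$. Two adjacent charts glue precisely when they give the same $x_i$ with the same decomposition. Thus pairs $(\cF,\sigma)$ correspond to chains with decompositions, modulo $Z_G(\rho)$. The formulas for $\ft$ are given by localization of characteristic classes at the fixed points. Invariant reductions are the $\rho$-fixed points of $G/P$, and their degrees are given by $\deg_x$. Degrees can only increase under specialization, so a destabilizing reduction degenerates to an invariant one. Hence $\cF$ is semistable if and only if $x$ is. By the proof of Lemma~\ref{fixed}, the invariant reductions of degree $0$ add up to $R:=R_{M_\rho}(x)$.

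Now let $A$ be the stabilizer of $x$ in $Z_G(\rho)$, and put $Z_1=A/T_A$ and $Z_2=Z_G(\rho)/T$. The stabilizer of a point of $Z_1$ or $Z_2$ lies in a maximal torus of $M_\rho$. By Lemma~\ref{fixed} and inclusion-exclusion, the points of $R$ with infinite stabilizer in such a group cancel. Computing $\orb[(Z_1\times Z_2\times R)/A]$ in two ways gives
$$
\wt(\cF,\sigma)=\frac{\orb[(Z_1\times R)/A]}{\chi(Z_1)}=\frac{\orb[(Z_2\times R)/A]}{\chi(Z_2)}.
$$
Finally $\chi(Z_2)$ is the order of the stabilizer of $\rho$ in $W$. Integrating over $x$ and summing over the $W$-orbits of $\rho$ proves the lemma.
\end{proof}

\subsection{Folded galleries}
A {\it loop} for $(w,\lambda)$ is a gallery of Weyl chambers $C^0,\dots,C^J=wC^0$ with markers $t_1\le\dots\le t_k$, such that $\lambda_i$ lies in the closure of $C^{t_i}$. Let $\gamma_t$ be the root which is positive on $C^{t-1}$ and negative on $C^t$. Choose $r$ of the steps, and let $f_t$ be the product, in increasing order, of the reflections $s_{\gamma_{t'}}$ at the chosen steps $t'\le t$. The choice is a {\it folding} if $f_Jw=1$. The gallery $f_tC^t$ is then closed, and it stands still at the chosen steps. These steps have roots $f_{t-1}\gamma_t$, which we call $\beta_1,\dots,\beta_r$, and we put $\xi:=\sum h_if_{t_i}\lambda_i$.

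The folding is {\it full} if the $\beta_j$ are a basis of $V$. Its lattice $\Gamma$ is the $\Z$-span of the $\beta_j$, which is also the span of the chosen $\gamma_t$. For a full folding and a generic vector $\omega=\sum\omega_j\beta_j$, put
$$
F(\omega):=\prod_{j=1}^\ell\tfrac12\big(\sgn\omega_j-\sgn(\beta_j,C^0)\big).
$$
Summing over the full foldings with lattice $\Gamma$, we define
\begin{equation}\label{kappa}
\kappa_{w,\Gamma}(\lambda,\zeta):=\frac1{\#W}\sum_{g\in W}\ \sum_{\text{foldings}}F(\xi+g\zeta).
\end{equation}
Let $\kappa_w^M$ be the sum of the $\kappa_{w,\Gamma}$ over the lattices $\Gamma$ spanned by roots of $M$. It can be computed in the root system of $M$, by deleting the other steps of the loop. Each $\Phi\cap\Gamma$ is the root system of some $M$. So by M\"obius inversion, a linear statement which holds for all $\kappa_w^M$ holds for all $\kappa_{w,\Gamma}$. We write $\bar\chi_P(\xi)$ for the average of $\chi_P(\xi+g\zeta)$ over $g\in W$.

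\begin{lemma}\label{loop}
The value of $\kappa_{w,\Gamma}$ does not depend on the loop.
\end{lemma}

\begin{proof}
Any two loops are related by four kinds of moves. The first moves a marker across a wall containing $\lambda_i$, which changes nothing. The second inserts a step and its reverse. A full folding cannot use both new steps. Those which use exactly one cancel in pairs, since $F$ is odd in each $\beta_j$. The other moves are braid moves and cyclic rotations, and for these we use a trace formula.

Take $M$ split over a finite field with $\sq$ elements, with Borel subgroup $\mathsf B$. Let $P=LU$ be a standard parabolic subgroup. Choose one chamber of $\fB(M)$ in each $U$-orbit, and consider the galleries of the same type as our loop which start there and end in the same orbit. The marked chambers contain points of type $\lambda_i$. Their projections to $\fa_P$, summed with weights $h_i$, give a vector $\xi$. Let $\mathrm{Tr}_P$ be the sum of $\bar\chi_P(\xi)/\#P$ over all these galleries. It is a combination of traces of products of Hecke operators and projectors on $U\backslash M/\mathsf B$. It is therefore invariant under braid moves and rotations.

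Translating by $L$ and $W_M$, we may assume that the galleries start at $C^0$, provided that $P$ runs over all parabolic subgroups containing $T$ and $\#P$ is replaced by $\#\mathsf B$. Retract them to the apartment from the chamber containing $\omega+\epsilon C^0$, where $\omega\in\fa_P^+$. They become foldings, with the same projection of $\xi$. A step away from this chamber has $\sq$ lifts, and a step towards it has one. A fold has $\sq-1$ lifts if $\beta_j$ is negative on this chamber, and none otherwise. Hence
$$
\sum_P\mathrm{Tr}_P=\frac1{\#\mathsf B}\sum_{\text{foldings}}\sq^{(J-r)/2}(\sq-1)^r\,\frac1{\#W}\sum_{g\in W}\chi_c\{\omega\in\mathcal C:(\xi+g\zeta,\omega)\ge0\}.
$$
Here $\mathcal C$ is the cone where $(\beta_j,\omega)\le0$ for all $j$, with strict inequality when $(\beta_j,C^0)>0$. The Euler characteristic vanishes unless the $\beta_j$ span $V$. For a full folding it is $F(\xi+g\zeta)$, as one sees by summing over the faces of $\mathcal C$. Since $\#\mathsf B$ is $(\sq-1)^\ell$ times a power of $\sq$, we obtain
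\begin{equation}\label{trace}
\Big(\sum_P\mathrm{Tr}_P\Big)\Big|_{\sq=1}=\kappa_w^M(\lambda,\zeta).
\end{equation}
This proves the remaining invariance.
\end{proof}

\subsection{Counting semistable chains}
For $P=LU$, each point of $\fB(M)$ lies in the $U$-orbit of a unique point of $\fB(L)$. So a chain $x$ projects to a chain $\bar x$ for $L$, which has a degree $\xi\in\fa_P$. We call $\bar x$ {\it reduced} if it is semistable modulo the centre of $L$. We need three known facts.

\begin{itemize}
\item[(a)] For each $x$ there is a unique $P$ for which $\bar x$ is reduced and $\xi\in\fa_P^+$. If $\xi=0$ for some $P$, then $x$ is semistable if and only if $\bar x$ is reduced \cite{Ke,Ki}.
\item[(b)] Suppose that $\bar x$ is reduced, and that the centre of $L$ acts on a representation by a character $\chi$. Then the $k$ filtrations of this representation, weighted by the $h_i$, are semistable of slope $(\chi,\xi)$ \cite{RR}.
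\item[(c)] If $\bar x$ is reduced, then $Q(\bar x)\ge-\frac12|\xi|^2$.
\end{itemize}

For rational $\lambda$, statement (c) is Bogomolov's inequality \cite[Theorem 3.4.1]{HL} combined with the Hodge index theorem. Both (b) and (c) are applied to the toric bundle of a multiple of $\bar x$. They extend to real $\lambda$ because semistability is constant on the cells of a rational polyhedral decomposition. For a fixed shape, all three facts persist in large characteristic.

\begin{proposition}\label{count}
The function $\kappa_{w,\Gamma}$ satisfies {\rm (K2)} for $Q=Q_w$. Moreover
\begin{equation}\label{orbcount}
\orb\,[Y_M(\fs)/T]=\sum_{(w,\lambda)}\sum_\Gamma\frac{\kappa^+_{w,\Gamma}(\lambda)}{[\Lambda^*:\Gamma]},
\end{equation}
where $(w,\lambda)$ has shape $\fs$ and $\Gamma$ is spanned by roots of $M$.
\end{proposition}

\begin{proof}
We may assume that $M$ is semisimple, since otherwise both sides vanish. We work over a finite field of large characteristic. Let $\mathsf K_i$ be the characteristic function of the $i$th class of pairs in $\fs$. For $\bar x,\bar x'\in\fB(L)$ put $\mathsf K_i^P(\bar x,\bar x'):=\sum_{x'\in U\bar x'}\mathsf K_i(\bar x,x')$. For a function $\phi$ of chains in $\fB(L)$, put
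$$
N_P(\phi):=\frac1{\#P}\sum_{\bar x}\phi(\bar x)\prod_i\mathsf K_i^P(\bar x_i,\bar x_{i+1}).
$$
Choosing a chamber at each $x_i$ writes $\mathsf K_i$ as a sum of Hecke operators. The number of choices specializes at $\sq=1$ to the number of Weyl chambers containing $\lambda_i$. So (\ref{trace}) and Lemma~\ref{loop} give
\begin{equation}\label{virtual}
\Big(\sum_PN_P(\bar\chi_P)\Big)\Big|_{\sq=1}=\frac1{\#W_M}\sum_{(w,\lambda)}\kappa_w^M(\lambda,\zeta).
\end{equation}

Suppose that $\bar x$ is reduced and that $\xi$ lies in the closure of $\fa_P^+$. We claim that $\prod\mathsf K_i^P$ is then the number of chains of shape $\fs$ over $\bar x$. Let $U_i\subset U$ be the stabilizer of $\bar x_i$, and let $\phi_i(g)=\mathsf K_i(\bar x_i,g\bar x_{i+1})$ for $g\in U$. The number of chains is $\#U\,(\phi_1*\dots*\phi_k)(1)/\prod\#U_i$. Expand this in irreducible representations of $U$. The trivial one gives $\prod\mathsf K_i^P$. Filter $U$ by the height of roots. In a nontrivial irreducible representation, the last term which acts nontrivially does so by a character of its graded piece $\mathfrak n$. The images of the $U_i$ span $\mathfrak n$. Otherwise a line in $\mathfrak n^*$ would have positive weight in all $k$ filtrations, contrary to (b). So some $U_i$ has no invariant vector, and $\phi_i$ acts by zero. This proves the claim. The proof applies to any invariant functions $\mathsf K_i$ and in any Levi subgroup.

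Apply (a) in each $L$. By the claim, and since $\mathsf K\mapsto\mathsf K^P$ is transitive, we find that
\begin{equation}\label{HN}
\sum_PN_P(\bar\chi_P)=\sum_{P}N_{P}\Big(1_{\mathrm{red}}\cdot\frac1{\#W}\sum_{g\in W}\prod_{\beta}\big(1_{(\beta,\xi)>0}-1_{(\varpi_\beta,\xi+g\zeta)>0}\big)\Big).
\end{equation}
Here $\beta$ runs over the simple roots of $\fa_P$, and the $\varpi_\beta$ are the dual basis. The product is Arthur's truncation function \cite{Ar}. If it is nonzero, then $(\beta,\xi)(\varpi_\beta,\xi+g\zeta)\le0$ for all $\beta$. Summing over $\beta$ gives $|\xi|\le|\zeta|$. The projection to $\fB(L)$ does not decrease inner products. So if (\ref{HN}) is nonzero, then (c) gives
$$
Q_w(\lambda)\ge Q(\bar x)\ge-\tfrac12|\zeta|^2
$$
for some $\bar x$. For regular $\lambda_i$ the shape determines $(w,\lambda)$ up to $W_M$, and (K2) follows from (\ref{virtual}). It extends to all $\lambda$ by Lemma~\ref{loop}.

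Now let $\zeta$ be small. Then only $\xi=0$ contributes to (\ref{HN}), and the product is $\chi_P(g\zeta)$. By the claim and (a), the mean of (\ref{HN}) over $\zeta$ is the number of points of $Y_M(\fs)$ divided by $\#M$. The same recursion shows that each variety occurring in $Y_M(\fs)$ has a point count which is a rational function of $\sq$, and hence a polynomial. By Katz's theorem \cite{Ka}, this polynomial is its $E$-polynomial. By Lemma~\ref{fixed} we may discard the points with infinite stabilizer in $T$. Since $\#M/(\sq-1)^\ell$ specializes to $\#W_M$, the {\it coarse} quotient of what remains has Euler characteristic $\sum_{(w,\lambda)}\sum_\Gamma\kappa^+_{w,\Gamma}(\lambda)$.

This coarse Euler characteristic equals $\sum_{t\in T}\orb[Y_M(\fs)^t/T]$. Exactly $[\Lambda^*:\Gamma]$ elements $t\in T$ are killed by $\Gamma$. So by Lemma~\ref{fixed}, the differences between the two sides of (\ref{orbcount}) for the groups $Z_M(t)^0$ add up to zero. For noncentral $t$ they vanish, by induction on $\dim M$. Hence the difference for $M$ vanishes as well.
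\end{proof}

\section{Dual lattices and the proof of Theorem~\ref{main}}\label{proof1}

Fix $w$ and $\Gamma$ for which a full folding occurs. Let $E=V^k$, with the form $Q=Q_w$. Put $c(\lambda):=\sum\lambda_iD_i\in H^2(S,V)$, and
$$
\cL_{w,\Gamma}:=\{\lambda\in(\Gamma^*)^k:\ c(\lambda)\in H^2(S,\Lambda)\}.
$$
Let $\Gamma^\vee$ be the lattice spanned by the $\beta_j^\vee$.

\begin{lemma}\label{dual}
The form $Q_w$ is nondegenerate and has $2\ell$ negative squares. The lattice $\Gamma^\vee$ is $(1-w)\Gamma^*$. The dual of $\cL_{w,\Gamma}$ is the lattice $\cL_{w,\Gamma^\vee}$ attached to $G^\vee$, and $|\cL_{w,\Gamma}|=|\Lambda|^{k-2}|\Gamma^\vee|/|\Gamma|$.
\end{lemma}

\begin{proof}
We have $w=s_\ell\cdots s_1$, where the $s_j$ are the reflections in a basis $\gamma_1,\dots,\gamma_\ell$ of $\Gamma$. Therefore
$$
(1-w)x=\sum_j(\gamma_j,x)\,s_\ell\cdots s_{j+1}\gamma_j^\vee .
$$
The vectors on the right are a basis of $\Gamma^\vee$. Hence $1-w$ is invertible and $(1-w)\Gamma^*=\Gamma^\vee$. In the same way $(1-w)(\Gamma^\vee)^*=\Gamma$. The classes $D_2,\dots,D_{k-1}$ are a basis of the unimodular lattice $H^2(S,\Z)$, and $\Lambda\subset\Gamma^*$. So $(c,\lambda_1,\lambda_k)$ identifies $\cL_{w,\Gamma}$ with $H^2(S,\Lambda)\oplus\Gamma^*\oplus\Gamma^*$. In these coordinates
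$$
Q_w=-\tfrac12\,c\cdot c+\big(\lambda_k,(1-w)\lambda_1\big),
$$
and all of the assertions can be read off.
\end{proof}

\begin{lemma}\label{kernel}
The function $\kappa_{w,\Gamma}$ is a kernel.
\end{lemma}

\begin{proof}
It is even, and it is a rational step function after $\zeta$ is rescaled by the factor which makes $H$ integral. Property (K1) follows from Lemma~\ref{loop}, since a loop for a generic $\lambda'$ near $\lambda$ is also a loop for $\lambda$. Property (K2) is in Proposition~\ref{count}.

For (K3) we choose a convenient loop. Fix a generic $\omega_0\in C^0$. For $i=1,\dots,k$ in turn, travel along the ray $\lambda_i+t\omega_0$ from $t=\infty$ to $t=0$ and back. Then follow a fixed gallery from $C^0$ to $wC^0$. The $i$th ray meets the wall of $\gamma$ at $t=-(\gamma,\lambda_i)/(\gamma,\omega_0)$. To a fold at $\gamma$ on this ray we attach the linear form $(\gamma,\lambda_i)$. To a fold on the final gallery we attach $(\gamma,\lambda_{k+1})$. Whether a given list of $\ell$ folds occurs depends only on the resulting forms $l_1,\dots,l_\ell$. Thus $\widehat\kappa(\lambda;1)$ is a finite sum of terms $\phi(l_1,\dots,l_\ell)\widehat F(\xi)$. Here $\phi$ is homogeneous of degree $0$, the vector $\xi$ is linear in $\lambda$, and $\widehat F$ is the Gaussian mean of $F$.

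Let $\Sigma$ be the common kernel of the $l_j$, and let $\tilde c=\sum f_{t_i}\lambda_i\,D_i$, so that $\xi=\tilde c\cdot H$. On $\Sigma$ each reflection fixes the point at which it is made, and so $Q_w=-\frac12\tilde c\cdot\tilde c$ there. The map $\tilde c$ has a kernel of dimension $2\ell$ in $E$. Hence $\Sigma\cap\ker\tilde c$ has dimension at least $\ell$. It lies in $\Sigma^\perp$, which has dimension at most $\ell$. So the two spaces coincide, and $\tilde c$ identifies $\Sigma/\Sigma^\perp$ with $H^2(S,V)$. It follows that the $l_j$ are orthogonal to each other, to themselves and to $\xi$, and that $\Delta_B$ acts on our term as $-\Delta_\xi$. Since $F$ is homogeneous of degree $0$, we have $(\xi\cdot\partial_\xi+\Delta_\xi/4\pi)\widehat F=0$. This is (K3).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We combine Lemma~\ref{loc} with (\ref{orbcount}). A homomorphism $\rho$ with $\rho(\mathsf e_i)=\exp(2\pi i\lambda_i^\circ)$ exists if and only if $c(\lambda^\circ)\in H^2(S,\Lambda)$. The lattice $\Gamma$ is spanned by roots of $M_\rho$ if and only if all $\lambda_i^\circ$ lie in $\Gamma^*$. So $\lambda^\circ$ runs over $\cL_{w,\Gamma}$. By (\ref{adm}), $a_i\in W\alpha_i$ determines a unique pair $(a_i,b_i)$ in the $W$-orbit of $(\alpha_i,\eta_i)$. The formulas for $\ft$ in Lemma~\ref{loc} give
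$$
q^n\,e\big(-m\cdot\su-\tfrac12\alpha\cdot\su\big)=q^{Q_w(\lambda)}\,e\big(B(\lambda-a/2,b)\big).
$$
Therefore
\begin{equation}\label{Ztheta}
Z_G(\tau;\alpha,\eta)=\frac1{\#W}\sum_{w,\Gamma}\frac1{|\Lambda|\,|\Gamma|}\sum_{(a,b)}\theta^+_{\cL_{w,\Gamma}}(\tau;a,b),
\end{equation}
where $(a,b)$ runs over the product of these $k$ orbits, and the kernel is $\kappa_{w,\Gamma}$. We define
\begin{equation}\label{Zhat}
\widehat Z_G(\tau;\alpha,\eta):=\frac1{\#W}\sum_{w,\Gamma}\frac1{|\Lambda|\,|\Gamma|}\sum_{(a,b)}\widehat\theta_{\cL_{w,\Gamma}}(\tau;a,b).
\end{equation}
The claims about convergence and about $c_N(y)$ follow from Proposition~\ref{thetaprop}.

The groups $G$ and $G^\vee$ have the same chambers, loops and foldings, and $F$ is unchanged when each $\beta_j$ is replaced by $\beta_j^\vee$. For fixed $w$, the map $\Gamma\mapsto\Gamma^\vee$ is a bijection by Lemma~\ref{dual}. Hence $\kappa_{w,\Gamma}$ is also the kernel attached to $(w,\Gamma^\vee)$ for $G^\vee$. By the same lemma,
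$$
\frac1{|\Lambda|\,|\Gamma|}\cdot\frac1{|\cL_{w,\Gamma}|}=|\Lambda|^{-k}\cdot\frac1{|\Lambda^*|\,|\Gamma^\vee|}.
$$
Applying Proposition~\ref{thetaprop}(1) to each term of (\ref{Zhat}) proves the theorem. \qed

\section{The holomorphic anomaly and the proof of Theorem~\ref{anomaly}}\label{proof2}

Fixing the flux restricts $c(\lambda^\circ)$ to a coset of $H^2(S,\Z\Phi^\vee)$. So (\ref{Zhat}) shows that $\widehat\cZ_{\Phi,\mu}$ depends only on $\Phi$ and $\mu$, and it is modular by Proposition~\ref{thetaprop}(2).

Let $\cG(s,u)$ now be the sum over $\Gamma$ of the functions (\ref{G}), with weights $|\Gamma|^{-1}$. We differentiate it at $s=0$, using the loop made of minimal galleries between the chambers which contain the points $\lambda_i+sv_i$. The Gaussian mean of $F$ is a function of $\sqrt y\,\xi$. Its gradient is a sum over the $\ell$ hyperplanes across which $F$ jumps.

Consider one such hyperplane $V_L$. It is spanned by all but one of the $\beta_j$. The remaining fold is made between the markers $i$ and $i+1$, at the wall of a root $\gamma$ with $(\nu,\gamma)>0$. Reflect the rest of the loop in this wall. That is, put $w'=s_\gamma w\in W_L$, and put $\lambda'_j=\lambda_j$ for $j\le i$ and $\lambda_j'=s_\gamma\lambda_j$ for $j>i$. Define $a',b',v'$ in the same way. Let
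$$
\sigma=(\gamma,\lambda_i'),\quad\sigma'=(\gamma,\lambda'_{i+1}),\quad
\upsilon=(\gamma,v'_i),\quad\upsilon'=(\gamma,v'_{i+1}),\quad p=2/|\gamma|^2 .
$$
The loop crosses this wall exactly when $\sigma+s\upsilon$ and $\sigma'+s\upsilon'$ have the same sign, and this sign is the jump of the corresponding factor of $F$. The other folds form a full folding for $\Phi_L$, with lattice $\Gamma'$ say. By Lemma~\ref{loop}, they add up to the mean $\widehat\kappa_{w',\Gamma'}$ for $\Phi_L$, evaluated at the projection of $\lambda'$. Furthermore
$$
Q_w(\lambda)=Q_{w'}(\lambda')+p\sigma\sigma',\qquad|\Gamma|=(\nu,\gamma)\,|\Gamma'| .
$$

The form $Q_{w'}$ has a two-dimensional radical, consisting of the $\lambda'\in(\R\nu)^k$ with $c(\lambda')=0$. The numbers $\sigma,\sigma'$ are coordinates on it. Modulo the radical, $\lambda'$ is given by its projection to $V_L^k$ and by $(\nu,c(\lambda'))=c_+H+c_-$. The only remaining integrality conditions are $\sigma\in\Z+(\gamma,a_i')$ and $\sigma'\in\Z+(\gamma,a'_{i+1})$. The sum over the radical is therefore Kronecker's series
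\begin{multline*}
\mathcal K:=\sum_{\sigma,\sigma'}\frac{\sgn(\sigma+s\upsilon)+\sgn(\sigma'+s\upsilon')}2\;q^{p\sigma\sigma'}\\
\times e\Big(p\sigma\big((\gamma,b'_{i+1})+u\upsilon'\big)+p\sigma'\big((\gamma,b'_i)+u\upsilon\big)\Big),
\end{multline*}
with $s\to0^+$. Let $B'$ be the bilinear form of $Q_{w'}$, and let $\partial_{\bar\tau}$ act on $\widehat\kappa$ as $\frac i2\partial_y$. Up to the constant phase $e(-B(a,b)/2)$, we have shown that
\begin{multline}\label{wall}
\partial_{\bar\tau}\cG(0,u)=\frac i2(2y)^{-1/2}\sum_{V_L,i,\gamma}\frac{\mathcal K}{(\nu,\gamma)}\sum_{\Gamma'}\frac1{|\Gamma'|}\\
\times\sum_{\lambda'}c_+e^{-2\pi yc_+^2}\,\widehat\kappa_{w',\Gamma'}\,q^{Q_{w'}(\lambda')}\,e\big(B'(\lambda',b'+uv')\big),
\end{multline}
where $\lambda'$ is taken modulo the radical. The derivative $\partial_s\cG(0,u)$ is given by the same formula, with $\frac i2(2y)^{-1/2}c_+$ replaced by $(2y)^{1/2}\sum_jh_j(\nu,v_j')$. These sums converge absolutely for small $\operatorname{Im}u>0$, by (\ref{major}). The sum over $\lambda'$ is a finite sum of products of a Siegel theta function and a series $\theta$ for $\Phi_L$.

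\subsection{Proof of Theorem~\ref{anomaly}}
(1) The series $\mathcal K$ has a pole at $u=0$ only if $(\gamma,a'_j)$ and $(\gamma^\vee,b'_j)$ are both integers for $j=i$ or $j=i+1$. This does not happen for regular $\alpha$. Nor does it happen after $(a,b)$ is moved by a small congruence subgroup. By (\ref{res}) and Proposition~\ref{thetaprop}(2), the derivative $\partial_X\cP$ vanishes at infinitely many $X$. So $\widehat\theta=\theta$, and (\ref{wall}) at $u=0$ is the required formula. The characteristics which occur for $\Phi_L$ are again regular.

(2) Now $a=b=0$, and we also sum over $w$. The terms of $\mathcal K$ with $\sigma\sigma'\ne0$ give an odd function of $u$, and the others are geometric series. This gives
$$
\mathcal K=-\frac1{2\pi ipu}\Big(\frac1\upsilon+\frac1{\upsilon'}\Big)+O(u).
$$
Since $\cP$ does not depend on $v$, we may average $v$ over its $W$-orbit. Let $\psi(v')=\sum_j(\psi_j,v'_j)$ be a linear form. After averaging, and summing over $\gamma$ with the weights $(\nu,\gamma)^{-1}$, we have
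\begin{equation}\label{tele}
\sum_i\Big(\frac1\upsilon+\frac1{\upsilon'}\Big)\psi(v')=\sum_j(\psi_j,\gamma^\vee).
\end{equation}
Indeed, $1/\upsilon$ for $i=j$ is $1/(\gamma,v_j)$, and $1/\upsilon'$ for $i=j-1$ is its negative. The two corresponding vectors $v'$ differ by $(\gamma,v_j)\gamma^\vee$ in the $j$th place. For $j=1$ we use the term $i=k$, after replacing $\gamma$ by $w'\gamma$ and $v$ by $s_\gamma v$.

By $W_L$-invariance, $\sum_\gamma\gamma/(\nu,\gamma)=n_L\nu$. The constant term of (\ref{wall}) is given by (\ref{tele}) with $\psi_j=-(\lambda'_{j-1}+D_j^2\lambda'_j+\lambda'_{j+1})$. The residue of $\partial_s\cG$ is given by (\ref{tele}) with $\psi_j=h_j\nu$. Let $\cP_{\Phi,\mu}$ be the polynomial whose value at $X=1/2iy$ is $\widehat\cZ_{\Phi,\mu}$, and abbreviate
$$
[\![f]\!]:=\sum_{V_L}\frac{n_L\,\#W_L}{\#W}\sum_cf\,\Omega_c\,\cP_{\Phi_L,c}.
$$
Since $\sum D_j=-K$, we find that at $X=0$
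\begin{align}
\partial_{\bar\tau}\cP_{\Phi,\mu}&=-\frac i2(2y)^{-1/2}\,[\![(K\cdot H)c_+^2+(K\cdot c_-)c_+]\!],\label{one}\\
\partial_X\cP_{\Phi,\mu}&=\frac{K\cdot H}{2\pi i}(2y)^{1/2}\,[\![1]\!].\label{two}
\end{align}

Two polynomials which obey the law of Proposition~\ref{thetaprop}(2) with the same weight, and which agree at $X=0$, are equal. The Siegel theta functions with coefficients $1$, $(K\cdot c_-)c_+$ and $c_+^2-1/4\pi y$ have weights $(\frac{k-3}2,\frac12)$, $(\frac{k-1}2,\frac32)$ and $(\frac{k-3}2,\frac52)$. The factor $1-2iyX$ has weight $(1,-1)$. Hence (\ref{two}) holds for all $X$. So does (\ref{one}), once $c_+^2$ is replaced by
$$
(1-2iyX)\Big(c_+^2-\frac1{4\pi y}\Big)+\frac1{4\pi y}.
$$
At $X=1/2iy$ this is $1/4\pi y$. Finally
$$
\partial_{\bar\tau}\widehat\cZ_{\Phi,\mu}=\Big(\partial_{\bar\tau}\cP_{\Phi,\mu}-\frac1{4y^2}\,\partial_X\cP_{\Phi,\mu}\Big)\Big|_{X=1/2iy},
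$$
and substituting gives the formula in the theorem. \qed

\subsection{Discussion of the identities implied by Theorems \ref{main} and \ref{anomaly}}

Let $S=\C\mathrm{P}^2$, and first let $G=\mathrm{PGL}_2$ with $|\beta|^2=2$. The stable chains are triples of distinct points of $\C\mathrm{P}^1$, with weights satisfying the triangle inequalities. Without surface operators we recover Klyachko's series $3\sum\mathcal H(N)q^{N/4}$, where $\mathcal H(N)$ is the Hurwitz class number. Theorem~\ref{anomaly} becomes the equation of \cite{Za,VW},
$$
\partial_{\bar\tau}\widehat Z_G=\frac3{16\pi i}\,y^{-3/2}\sum_{n\in\Z}\bar q^{\,n^2/4}.
$$

The constant term of $Z_G(\tau;0,0)$ is the weight of the trivial bundle, which is the contribution of $\lambda=0$ to (\ref{Ztheta}). It is a sum of solid angles over the full foldings of reduced words. The table lists the values in ranks one and two.

\medskip
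\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$G$ & $\mathrm{PGL}_2$ & $\mathrm{PGL}_3$ & $\mathrm{SO}_5$ & $G_2$\\
\hline
constant term & $-1/4$ & $1/9$ & $9/64$ & $151/864$\\
\hline
\end{tabular}
\end{center}
\medskip

\noindent
For $G_2$, the elements of length $2$, $4$ and $6$ give
$$
\frac1{12}\Big(2\cdot\frac5{12}+2\cdot\frac13\Big(1+\frac13\Big)+3\cdot\frac14\cdot\frac12\Big)=\frac{151}{864}.
$$
The first two entries agree with \cite{VW,Ma}. The last two agree with the values of the $\mathcal N=4$ Yang-Mills matrix integrals in \cite{St}.

We close with a numerical observation which leads back to \cite{MO}. We have not proved it, and nothing above depends on it. In rank one with half-integral weights, one meets the following sum over odd positive $l_1,l_2,l_3$ satisfying the triangle inequalities:
$$
\sum\Big(\frac{-4}{l_1l_2}\Big)\,q^{(2l_1l_2+2l_2l_3+2l_3l_1-l_1^2-l_2^2-l_3^2)/8}.
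$$
Its quotient by $\big(\sum_{n\ge0}q^{(2n+1)^2/4}\big)^2$ begins
$$
q^{-1/8}\big(1-q+q^2+2q^3-q^4-4q^5+\cdots\big).
$$
These are the first six coefficients of $-\frac12H_{4B}(\tau)$, where $H_{4B}$ is the Mathieu moonshine series of the class $4B$ of $M_{24}$ \cite{CDH}.

\end{document}
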